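\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\nor}[1]{\lVert #1\rVert}
\newcommand{\wl}[1]{|#1|_{\mathrm w}}
\newcommand{\tri}{\triangleright}

\title[A Tits alternative for subalgebras]{A Tits alternative for subalgebras of group algebras of hyperbolic groups and rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

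\begin{document}
\begin{abstract}
Let $\G$ be a hyperbolic group or a lattice in a rank one simple Lie group. We prove that a unital $C^*$-subalgebra of $C^*_r\G$ generated by elements of the group ring, or by elements with exponentially decaying Fourier coefficients, either has an amenable trace or contains $C^*_r\F_2$. In the second case its weak closure contains the free group factor $L\F_2$.
\end{abstract}
\maketitle

\section*{Introduction}

Ozawa and Popa \cite{OP} proved that the free group factors are strongly solid. Sinclair \cite{Si} established the same for the factors of lattices in $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$, and Chifan and Sinclair \cite{CS} for those of hyperbolic groups. These theorems carry facts about subgroups over to subalgebras, and they tell us what a nonamenable subfactor \emph{cannot} have: a Cartan subalgebra, a tensor decomposition, central sequences. The basic fact about what a nonamenable subgroup \emph{does} have is the Tits alternative \cite{Ti,Gr}: it contains $\F_2$. Asking the same of subalgebras is the operator algebraic form of von Neumann's problem.

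Popa \cite{Po} showed that free families always exist in an ultrapower, but this holds for the hyperfinite factor too. Gaboriau and Lyons \cite{GL} found free groups in the Bernoulli orbit relation of every nonamenable group. Closest to our subject, Bowen \cite{Bo} proved a Tits alternative for equivalence relations acting on bundles of hyperbolic spaces. These last two results rest on a Cartan subalgebra, and strong solidity says that our subalgebras have none. We prove an alternative without one, under a decay condition on the generators.

\begin{defn}
Let $\G$ be a finitely generated group with word length $\wl{\cdot}$. An element $x=\sum x(g)g$ of $L\G$ is \emph{analytic} if $\sum|x(g)|^2\exp(t\wl g)<\infty$ for some $t>0$.
\end{defn}

Throughout, $\G$ is a hyperbolic group, or a lattice, uniform or not, in a simple Lie group of real rank one with finite center and finitely many components.

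\begin{thm}\label{thm:A}
Let $A\subset C^*_r\G$ be a unital $C^*$-subalgebra generated by analytic elements, for instance by any subset of $\C\G$. Then exactly one of the following holds:
\begin{enumerate}
\item $A$ has an amenable tracial state;
\item there is a unital trace-preserving embedding $C^*_r\F_2\subset A$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:B}
Let $Q\subset L\G$ be a von Neumann subalgebra containing analytic elements $x_1,\dots,x_n$ with $\sum x_i^*x_i\geq1>\nor{\sum x_i\otimes\bar x_i}$. Then $Q$ contains $L\F_2$.
\end{thm}

A trace on $A$ is \emph{amenable} if it extends to an $A$-central state on $\mathbb B(\ell^2\G)$. If $A$ is generated by a subgroup, (1) says that the subgroup is amenable. In general $A$ need not contain any nontrivial group element. The group may have property (T), and we use neither cocycles nor matrix approximations.

By Connes' theorem \cite{Co}, a $\mathrm{II}_1$ factor is nonamenable exactly when it contains elements satisfying the inequalities of Theorem \ref{thm:B}. Thus a subfactor contains $L\F_2$ as soon as its nonamenability is witnessed by analytic elements. This falls short of the alternative for arbitrary von Neumann subalgebras of $L\G$, which we do not prove. Nor do we treat the case where $A''$ is nonamenable but $A$ has a non-normal amenable trace.

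The main difficulty is that freeness is not an open condition. Ping-pong estimates for linear combinations of group elements hold only up to an error, and they give only approximate freeness. We aim instead at an open condition from which exact freeness can be recovered, namely that the free cumulants of length $k$ are within $\lambda^k$ of the semicircular ones for \emph{all} $k$. We verify it for two Gaussian combinations of long words in the generators of $A$. Their Fourier supports may be all of $\G$, so classical small cancellation does not apply. The substitute is that each of them, cut anywhere away from its ends, is a matrix of exponentially small norm. A version of Dehn's algorithm then realizes multiplication by these elements as a small perturbation of creation plus annihilation on a Fock space.

\section{Preliminaries}

\subsection{Hyperbolicity}
The group $\G$ acts properly on a geodesic hyperbolic space, its Cayley graph or the symmetric space. Fix a base point $o$ and write $g$ for $go$. Put $|g|=d(1,g)$ and $(x|y)_z=\frac12(d(x,z)+d(z,y)-d(x,y))$. Fix $\delta$ such that $(x|y)_z\geq\min\{(x|u)_z,(u|y)_z\}-\delta$, and such that the points of $[z,x]$ and $[z,y]$ at a common distance $t\leq(x|y)_z$ from $z$ are $\delta$-close.

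We have $|g|\leq C\wl g$ and $\#\{g:|g|\leq t\}\leq C\exp(Ct)$. Consequently
\begin{equation}\label{eq:count}
\#\{v\in\G:(1|g)_v\leq t,\ |v|\leq T\}\leq C(1+T)\exp(Ct)\qquad(g\in\G).
\end{equation}
Every point of a geodesic $[1,g]$ lies within $C\log(2+\wl g)$ of $\G$, by \cite[III.H.1.6]{BH} applied to a word path.

\begin{lem}\label{lem:chain}
Let $k_1,\dots,k_m\in\G$, $\gamma_i=(k_i^{-1}|k_{i+1})_1$ and $\gamma_0=\gamma_m=0$. If all the numbers $|k_i|-\gamma_{i-1}-\gamma_i-2\delta$ are positive, then $|k_1\cdots k_m|$ is at least their sum.
\end{lem}

\begin{proof}
Put $x_i=k_1\cdots k_i$. It suffices to show that $(1|x_{i+1})_{x_i}\leq\gamma_i+\delta$. By induction, $(x_{i-1}|1)_{x_i}=|k_i|-(1|x_i)_{x_{i-1}}>\gamma_i+\delta$. Since $\gamma_i=(x_{i-1}|x_{i+1})_{x_i}$, the hyperbolic inequality gives the claim.
\end{proof}

\subsection{Rapid Decay}
The group $\G$ has the rapid decay property \cite{Jo,dH,CR}: there is $\nu$ such that $\nor x\leq C\nor{(1+\wl\cdot)^\nu x}_2$. For a length function $\psi$, put
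\[\nor x_{\psi}=\nor{(1+\wl\cdot)^\nu\exp(\psi)\,x}_2.\]
Since $(1+\wl{gh})^\nu\leq2^\nu\big((1+\wl g)^\nu+(1+\wl h)^\nu\big)$, rapid decay gives
\begin{equation}\label{eq:alg}
\nor{xy}_\psi\leq C\nor x_\psi\nor y_\psi .
\end{equation}
This applies equally to the absolute values of the coefficients, so bounded weights may be inserted in the convolution.

We write $\nor\cdot_{(t)}$ when $\psi=t\wl\cdot$, and $\cS_t\subset C^*_r\G$ for the corresponding Banach $*$-algebra. The analytic elements form $\bigcup_{t>0}\cS_t$.

\subsection{Amenable Traces and Spectral Gap}
The group $\G$ has the Akemann--Ostrand property: the left and right regular representations induce a homomorphism from $C^*_r\G\otimes_{\min}C^*_r\G$ to the Calkin algebra of $\ell^2\G$ (see \cite{Sk,Oz} and \cite[Chapter 15]{BO}). Let $\bar x$ denote the element whose coefficients are conjugate to those of $x$.

\begin{lem}\label{lem:gap}
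Let $A$ be as in Theorem \ref{thm:A}, with no amenable trace. There are $t>0$, $0<\rho<1$ and a family of unitaries $u_1,\dots,u_n\in A\cap\cS_t$, closed under adjoints, with the following properties. Put
\[\mathbf u=\tfrac1n\sum u_k\otimes\bar u_k,\quad\Phi=\tfrac1n\sum\operatorname{Ad}u_k,\quad A_0=C^*(u_1,\dots,u_n),\quad D=A_0'\cap L\G.\]
Then $\nor{\mathbf u}\leq\rho$ and $\nor{\Phi^m-E_D}_{\mathbb B(\ell^2\G)}\leq\rho^m$. The algebra $D$ is finite dimensional and contained in $\cS_t$, and the center of $A_0''$ is contained in $A_0$.
\end{lem}

\begin{proof}
The unitaries $\exp(ix)$, for $x=x^*\in A$ analytic, are analytic and generate $A$. Suppose that $\nor{\mathbf u}=1$ for every finite symmetric family of them containing $1$. Then there is a net of unit Hilbert--Schmidt operators almost commuting with $A$, and hence an amenable trace. So some such family has $\nor{\mathbf u}<1$.

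The self-adjoint contraction $\Phi$ satisfies $\Phi\geq-1+2/n$, and its essential norm is at most $\nor{\mathbf u}$. Its fixed space is $L^2(D)$. This gives $\rho$ and shows that $D$ is finite dimensional.

Choose $t$ with all $u_k\in\cS_t$. For $x\in\cS_t$, the element $\Phi^{m+1}x-\Phi^mx$ is $O(\rho^m)$ in $\ell^2\G$ and $O(C^m)$ in $\cS_t$. By H\"older's inequality, $\Phi^mx$ converges to $E_D(x)$ in $\cS_{t'}$ for small $t'>0$. Taking $x\in\C\G$ gives $D\subset\cS_{t'}$. Taking $x$ in the $*$-algebra generated by the $u_k$ gives the last assertion. Now replace $t$ by $t'$.
\end{proof}

\section{Small Cumulants}

We index the free cumulants $\kappa(w)$ of a pair by the nonempty words $w$ in $\{1,2\}$; see \cite{NS}. Those of a standard free semicircular pair are $\kappa^0(11)=\kappa^0(22)=1$, and $\kappa^0(w)=0$ otherwise.

The first result is a variant of the free transport theorem of Guionnet and Shlyakhtenko \cite{GS}, whose hypothesis concerns a potential rather than cumulants. We prove it by Moser's method.

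\begin{prop}\label{prop:transport}
There is $\lambda_0>0$ with the following property. Let $x_1,x_2$ be self-adjoint elements of a unital $C^*$-algebra with a faithful tracial state. If $|\kappa(w)-\kappa^0(w)|\leq\lambda_0^{|w|}$ for all $w$, then $C^*(1,x_1,x_2)$ contains a standard free semicircular pair.
\end{prop}

\begin{proof}
Put $\kappa'=\kappa-\kappa^0$. For $t\in[0,1]$, let $\tau_t$ be the functional on $\C\langle y_1,y_2\rangle$ with cumulants $\kappa^0+t\kappa'$. It is tracial and hermitian. There are at most $4^k$ noncrossing partitions of $k$ points, so $|\tau_t|\leq6^k$ on monomials of degree $k$. In particular $\nor{x_i}\leq6$.

Let $\cA_a$ be the Banach algebra of series $\sum c_wy_w$ with norm $\sum|c_w|a^{|w|}$, and let $\partial_j$ be the free difference quotients. The maps $\Delta_j=(\tau_t\otimes\mathrm{id})\partial_j$ and $\Delta'_j=(\mathrm{id}\otimes\tau_t)\partial_j$ are contractions of $\cA_{10}$, continuous in $t$. Put $\Delta_\emptyset=\mathrm{id}$ and $\Delta_{jw}=\Delta_w\Delta_j$. Singling out the block of the first letter in the moment--cumulant formula gives
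\begin{equation}\label{eq:SD}
\tau_t(y_iP)=\tau_t(\Delta_iP)+t\sum_w\kappa'(iw)\,\tau_t(\Delta_wP),
\end{equation}
where the empty word is included in the sum.

For $\xi\in\cA_{10}^2$, define $H_\emptyset=1$ and $H_{jw}=H_w\xi_j-\Delta'_jH_w$. On the ball $\max_j\nor{\xi_j-y_j}\leq1$, the map $\xi\mapsto H_w$ is bounded by $12^{|w|}$ and is $|w|12^{|w|}$-Lipschitz. So for small $\lambda_0$ the contraction principle gives a solution, continuous in $t$, of
\[\xi_i=y_i-t\sum_w\kappa'(iw)H_w(\xi).\]
Let $\varepsilon_j(P)=\tau_t(\xi_jP)-\tau_t(\Delta_jP)$. The Leibniz rule gives
\[\tau_t(H_{jw}P)=\tau_t(H_w\Delta_jP)+\varepsilon_j(PH_w).\]
By induction, the functional $P\mapsto\tau_t(H_wP)-\tau_t(\Delta_wP)$ has norm at most $|w|12^{|w|}\max\nor{\varepsilon_j}$. Inserting this in \eqref{eq:SD} gives $\max\nor{\varepsilon_j}\leq\frac12\max\nor{\varepsilon_j}$. Hence $\tau_t(H_wP)=\tau_t(\Delta_wP)$ for all $w$ and $P$.

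Now differentiate the moment--cumulant formula in $t$. This distinguishes one block. Averaging over the choice of a starting letter in that block, we obtain
\[\frac d{dt}\tau_t(P)=\sum_{i,w}\frac{\kappa'(iw)}{|w|+1}\,\tau_t(\Delta_w\mathcal D_iP)=\sum_i\tau_t(v_{t,i}\,\mathcal D_iP),\]
where $\mathcal D_i$ is the cyclic derivative and $v_{t,i}=\sum_w\kappa'(iw)H_w/(|w|+1)$. As $\tau_t$ is hermitian, we may replace $v_{t,i}$ by its self-adjoint part. For small $\lambda_0$ it has norm at most $\frac12$ in $\cA_{10}$. Thus $\frac d{dt}\tau_t(P)=\tau_t(dP[v_t])$, where $dP[v]$ is the derivative of $P$ in the direction $v$. This identity extends to $P\in\cA_8$.

Solve $dY/dt=v_t(Y)$ in $\cA_8^2$ with $Y(u)=y$. The solution is self-adjoint and stays within $\frac12$ of $y$. Let $G_u$ be its value at time $0$. The flow property gives $\partial_uG_u=-dG_u[v_u]$ in $\cA_7^2$. Therefore $\tau_u(P(G_u))$ is independent of $u$ for every polynomial $P$. Since $G_0=y$, the pair $G_1(x_1,x_2)$ has law $\tau_0$.
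\end{proof}

We shall estimate cumulants through a Fock model, in the manner of Voiculescu and Haagerup's treatment of the $R$-transform (see \cite{NS}). Let $\cV$ be a Banach space. Let $\cF=\C\Omega\oplus\bigoplus_{q\geq1}\cV^{\otimes q}$ be the algebraic direct sum of its projective tensor powers. For a bounded map $T:\cV^{\otimes q}\to\cV^{\otimes p}$, let $L(T)$ act as $T\otimes\mathrm{id}$ on tensors of length at least $q$, and as $0$ on shorter ones. For $0<\lambda\leq1$ and a series $\mathbf T=\sum L(T^{p,q})$ with $p$ bounded, put
\[\nor{\mathbf T}_\lambda=\sum\lambda^{-p-q}\nor{T^{p,q}}.\]
A product $L(T)L(T')$ is again of the form $L(\cdot)$, and this norm is submultiplicative. Fix $f_1,f_2\in\cV$ and $f_1^*,f_2^*\in\cV^*$ of norm one with $f_i^*(f_j)=\delta_{ij}$.

\begin{lem}\label{lem:fock}
Let $\lambda\leq1/20$, and suppose that $\nor{\mathbf X_i-L(f_i)-L(f_i^*)}_\lambda\leq\lambda^3$ for $i=1,2$. Let $\omega=(\omega_q)_{q\geq0}$ be a functional on $\cF$ with $\omega(\Omega)=1$ and $\sum_{q\geq1}\lambda^{-q}\nor{\omega_q}\leq\lambda^3$. Then the cumulants of $P\mapsto\omega(P(\mathbf X_1,\mathbf X_2)\Omega)$ satisfy $|\kappa(w)-\kappa^0(w)|\leq(3\lambda)^{|w|}$.
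\end{lem}

\begin{proof}
The operator $\mathbf B=1+\sum_{q\geq1}L(\omega_q)$ is invertible and fixes $\Omega$, and $\omega(\zeta)$ is the vacuum coefficient of $\mathbf B\zeta$. Replacing $\mathbf X_i$ by $\mathbf B\mathbf X_i\mathbf B^{-1}$, we may assume that $\omega$ is the vacuum functional and that $\mathbf X_i=L(f_i)+L(f_i^*)+\mathbf E_i$ with $\nor{\mathbf E_i}_\lambda\leq\lambda$.

Expand a moment of length $k$ into products of terms $L(T)$. Read from right to left, each term removes some tensor factors and deposits others. In a product which leads from $\Omega$ back to $\Omega$, join two positions if one removes a factor deposited by the other. Factors are removed in the reverse order of their deposit. So the connected components form a noncrossing partition, and the value of the product is the product of the values of its components. Conversely, every noncrossing partition with a connected product on each block occurs exactly once. Hence $\kappa(w)$ is the sum of the connected products.

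The terms $L(f_i)$ and $L(f_i^*)$ each involve a single tensor factor. Apart from the products $L(f_i^*)L(f_j)$, which give $\kappa^0$, each such term in a connected product is joined to a term of some $\mathbf E_j$. Thus $k\leq\sum(1+p+q)$, where the sum runs over the terms $L(T^{p,q})$ taken from the $\mathbf E_j$. The total contribution of these products is therefore at most $\lambda^k(2+\lambda^{-1}\max\nor{\mathbf E_j}_\lambda)^k\leq(3\lambda)^k$.
\end{proof}

\section{Random Letters}

We keep the notation of Lemma \ref{lem:gap} and let $N\to\infty$. Constants do not depend on $N$. We write $a\lesssim b$ for $a\leq N^{O(1)}b$, and call a quantity \emph{negligible} if it is $O(\exp(-cN))$ for some $c>0$.

\subsection{Gaussian Elements}
For a word $w$ in $\{1,\dots,n\}$, let $u_w$ be the corresponding product. With independent standard complex Gaussians $\gamma_w$, put
\[Z=n^{-N/2}\sum_{|w|=N}\gamma_wu_w,\qquad X=(Z+Z^*)/\sqrt2\in A_0 .\]
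Then $\E[XyX]=\Phi^N(y)$, and the covariance
\[\Sigma(g,h)=\E\big[X(g)\overline{X(h)}\big]=\mathbf u^N(g,h)\]
is a positive matrix of trace $1$ with $\nor\Sigma_{\mathrm{HS}}\leq\rho^N$. Let $X_1,X_2$ be independent copies of $X$.

By \eqref{eq:alg}, $\nor{u_w}_{(t)}\leq C^{|w|}$. So there is $K\geq1$ such that the part of $u_w$ outside $W_{|w|}$ is at most $\rho^{|w|}$, both in $\cS_{t/2}$ and in operator norm, where $W_m=\{g:\wl g\leq Km\}$. Also $\E\nor{X1_B}_2^2\leq(\#B)^{1/2}\rho^N$ for every finite set $B$. Hence, for small $c_0,t_0>0$, the truncations
\[F_i=X_i1_\Lambda,\qquad\Lambda=\{g\in W_N:|g|\geq c_0N\},\]
are self-adjoint and satisfy, with probability tending to $1$,
\begin{equation}\label{eq:trunc}
\nor{X_i}_2\leq N,\qquad\nor{X_i-F_i}_{(t_0)}\text{ is negligible}.
\end{equation}
Fix $K_1\geq1$ with $|g|\leq K_1N$ on $W_N$.

Let $F=F_1$ or $F_2$. A \emph{block of shape $(\alpha,\beta)$}, where $\alpha,\beta=O(N)$, is a matrix with $\exp(O(N))$ columns $(a,v)$ and rows $(b,v')$. Here $a,b\in\G$ satisfy $|a|=\alpha+O(\log N)$ and $|b|=\beta+O(\log N)$, and $v,v'$ are auxiliary labels. The entries are $F(ab)$ on a deterministic set of positions and $0$ elsewhere. We require that $|ab|=\alpha+\beta+O(\log N)$ at these positions, and that each pair $(a,b)$ occurs in $N^{O(1)}$ of them.

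\begin{lem}\label{lem:block}
There is $c>0$ such that, with probability at least $1-\exp(-N^2)$, a given block $B$ of shape $(\alpha,\beta)$ satisfies $\nor B\lesssim\exp(-c\min\{\alpha,\beta\})$.
\end{lem}

\begin{proof}
A centered Gaussian matrix of size $d_1\times d_2$ satisfies
\[\mathbb P(\nor B\geq x)\leq(d_1+d_2)\exp(-x^2/2\sigma^2),\qquad\sigma^2=\max\{\nor{\E BB^*},\nor{\E B^*B}\};\]
see \cite[Theorem 1.5]{Tr}. We take $x=2N\sigma$. Since $X=X^*$, the two variances are treated in the same way, and it suffices to prove $\nor{\E BB^*}\lesssim\exp(-2c\beta)$.

Let $G_a$ be the set of products $ab$ occurring in the columns $(a,\cdot)$. Summing over columns gives
\[\nor{\E BB^*}\lesssim\sum_a\nor{1_{G_a}\Sigma1_{G_a}}_{\mathrm{HS}}.\]
Let $m=\lfloor c'\beta\rfloor$, with $c'$ so small that $m\leq N$ and $|\cdot|\leq\beta/2$ on $W_m$. (We may assume $\beta\geq0$.) If $g\in G_a$ and $k\in gW_m$, then $(1|g)_a=O(\log N)$ and $(g|k)_a\geq\beta/2-O(\log N)$. It follows that $(1|k)_a=O(\log N)$. By \eqref{eq:count}, the sets $G_aW_m$ have multiplicity $N^{O(1)}$.

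The matrix $\Sigma$ is the average of the rank one projections onto the vectors $u_wu_{w'}$, with $|w|=N-m$ and $|w'|=m$. Truncating each $u_{w'}$ to $W_m$ changes it by at most $3\rho^m$ in trace norm, and hence changes our sum by $\lesssim\rho^m$. As a function on $\G\times\G$, the new matrix is $\mathbf u^{N-m}\mathbf t$, where $\mathbf t$ is supported on $W_m\times W_m$ and has operator norm at most $4\rho^m$. Its restriction to $G_a\times G_a$ has $\ell^2$-norm at most
\[4\rho^m\nor{\mathbf u^{N-m}1_{G_aW_m\times G_aW_m}}_2\leq4\rho^m\sum_{k\in G_aW_m}\mathbf u^{N-m}(k,k),\]
because the matrix $\mathbf u^{N-m}(\cdot,\cdot)$ is positive. Its trace is $1$, so the sum over $a$ is $\lesssim\rho^m$.
\end{proof}

We will use this lemma for $\exp(O(N))$ blocks. With probability tending to $1$, it holds for all of them at once.

Convolution operators are cut into blocks as in the proof of rapid decay \cite{Jo,dH}. Consider a matrix with columns $(x,v)$ and rows $(y,v')$, where $x,y\in\G$, and with entries $F(x^{-1}y)$ on a deterministic set of positions, $N^{O(1)}$ for each $(x,y)$. Split it into $N^{O(1)}$ \emph{pieces} according to the values of $\lfloor|x^{-1}y|\rfloor$ and $\lfloor|y|\rfloor-\lfloor|x|\rfloor$. On each piece the cancelled length $\alpha=(1|y)_x$ and the surviving length $\beta=(1|x)_y$ are constant up to $O(1)$.

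The center of the triangle $1,x,y$ is then determined up to $O(1)$ by $x$ alone, and also by $y$ alone. It is within $O(\log N)$ of $\G$, as it lies near $[x,y]$. Group the columns, and likewise the rows, according to a chosen element $p\in\G$ near this center. Each group of columns meets $N^{O(1)}$ groups of rows, and conversely. Each resulting submatrix is a block of shape $(\alpha,\beta)$, with $a=x^{-1}p$ and $b=p^{-1}y$. Thus
\begin{equation}\label{eq:cut}
\text{the norm of a piece is}\ \lesssim\ \text{the supremum of the norms of its blocks.}
\end{equation}
If the set of positions is defined by a condition on $(v,x^{-1}y,v')$, then all blocks of a piece are submatrices of a single block.

\subsection{Marks and Cancellation}
Let $R=\varepsilon_1N$ and $r=\varepsilon N$. The positive constants $\varepsilon_1$, $\varepsilon$ and $s$ will be chosen small, in this order, and in particular so that $100r\leq R\leq c_0N/100$. Call $h\in\G$ \emph{short} if $|h|\leq4r$, and \emph{long} otherwise.

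Let $\cB$ be the Banach algebra with norm $\nor\cdot_*=\nor\cdot_{s|\cdot|}$. We take $s$ so small that $2s|\cdot|\leq\min\{t,t_0\}\wl\cdot$. Then $D\subset\cB$, and $\nor{X_i-F_i}_*$ is negligible.

Choose $D_N=O(\log N)$ such that the geodesics $[1,g]$, $g\in\Lambda$, lie within $D_N-10\delta$ of $\G$. Write $v\preceq h$ if $(1|h)_v\leq2D_N$. For $\ell\in\{r,R\}$, let $\sigma_\ell(h)\in\G$ be an element within $D_N$ of the point at distance $\ell$ along a fixed geodesic $[1,h]$, if such an element exists. Conditions involving an undefined $\sigma_\ell(h)$ count as false.

Let $V=\{v\in\G:r/2\leq|v|\leq2R\}$. A \emph{marked element} is a function $Y$ on $\G\times V$ with $\nor Y_*^2=\sum_v\nor{Y(\cdot,v)}_*^2<\infty$. These form a left $\cB$-module $\cM$. Define $T_j:\cM\to\cB$ by
\[T_jY=\sum_{x,v}\ \sum_{g\succeq v}Y(x,v)F_j(g)\,xg .\]
Define $T_j',T_j'':\cM\to\cM$ by the same formula, with $xg$ replaced respectively by
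\[\sum_{v'\in V,\ v'\preceq g^{-1}}\delta_{(xg,v')}\qquad\text{and}\qquad\delta_{(xg,\,\sigma_R(g^{-1}))}.\]
Finally, for $y\in\cB$ put
\[y^\sharp=\sum_{h\text{ long}}y(h)\,\delta_{(h,\,\sigma_r(h^{-1}))},\qquad M_iy=\sum_{g}\sum_{h\text{ short}}F_i(g)y(h)\,\delta_{(gh,\,h^{-1}\sigma_R(g^{-1}))}.\]
Clearly $\nor{y^\sharp}_*\leq\nor y_*$. The right action $(x,v)\cdot h=(xh,h^{-1}v)$ preserves $xv$, so \eqref{eq:alg} applies to it for each value of $xv$. Hence $\nor{M_i}\lesssim\exp(sK_1N)$.

\begin{prop}\label{prop:letters}
For suitable $\varepsilon_1,\varepsilon,s$, the operators
\[T_j,\quad T'_j,\quad T''_j,\quad T_j'M_i,\quad T_j''M_i,\quad T_jM_i-\delta_{ij}E_D\]
have negligible norm for $\nor\cdot_*$, with probability tending to $1$.
\end{prop}

\begin{proof}
\emph{The first five operators.} We begin with unweighted $\ell^2$-norms. Lemma \ref{lem:block}, applied to blocks with the single column $a=v$, gives
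\begin{equation}\label{eq:cone}
\nor{F_j1_{\{g\succeq v\}}}_2\lesssim\exp(-cr/2)\qquad(v\in V).
\end{equation}
Fix $\eta\in(0,1)$ with $\#\{a:|a|\leq2\eta r\}\leq C\exp(cr/4)$, and put $c_1=\min\{c\eta,c/4\}$. Cut $T_j$, $T'_j$ and $T_j''$ as in \eqref{eq:cut}. There are four cases.
\begin{enumerate}
\item If $\alpha,\beta\geq\eta r$, the block has norm $\lesssim\exp(-c_1r)$ by Lemma \ref{lem:block}.
\item If $\alpha<\eta r$, fix $a$. Each column $(a,v)$ is bounded by \eqref{eq:cone}, and each row has $N^{O(1)}$ entries in these columns. Summing over $a$, we again get $\lesssim\exp(-c_1r)$.
\item If $\beta<\eta r$ and the operator is $T_j'$ or $T''_j$, the same argument applies with rows and columns exchanged, since $|F_j(g)|=|F_j(g^{-1})|$.
\item If $\beta<\eta r$ and the operator is $T_j$, the block has norm $\lesssim1$. On this piece $|xg|\leq|x|-c_0N/2$.
\end{enumerate}
Now restore the weights, by cutting rows and columns into dyadic level sets of the weight. In case (4) this multiplies the bound by $\lesssim\exp(-sc_0N/2)$. In the other cases it multiplies the bound by $\lesssim\exp(sK_1N)$. If $4sK_1\leq c_1\varepsilon$, then $\nor{T_j}$ is negligible and $\nor{T_j'},\nor{T_j''}\lesssim\exp(-3sK_1N)$. This proves the first five assertions.

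\emph{The last operator.} For $g,g'\in\Lambda$ and $h$ short, let $\mathsf c(g,h,g')$ be the indicator of $h^{-1}\sigma_R(g^{-1})\preceq g'$. Then
\[T_jM_ih=\sum_{g,g'}\mathsf c(g,h,g')F_i(g)F_j(g')\,ghg'.\]
Put $x=gh$ and $y=ghg'$. The point of $[1,g]$ at distance $R$ from $g$ is $\delta$-close to a point of $[1,x]$ whose distance from $x$ lies in $[R-4r,R+4r]$. Consequently
\begin{equation}\label{eq:c}
(1|y)_x\geq2R\ \Longrightarrow\ \mathsf c(g,h,g')=1\ \Longrightarrow\ (1|y)_x\geq R/2 .
\end{equation}

If $|y|\leq10R$, then $\mathsf c=1$. So on this ball $T_jM_ih$ agrees with $F_ihF_j$, which is negligibly close in $\ell^2$ to $X_ihX_j$ by \eqref{eq:trunc}. By Wick's formula and the Cauchy--Schwarz inequality, each coefficient of $X_ihX_j$ has variance at most $2\nor\Sigma_{\mathrm{HS}}^2\leq2\rho^{2N}$. The mean of $X_ihX_j$ is $\delta_{ij}\Phi^N(h)$. For small $\varepsilon_1$, Chebyshev's inequality therefore shows that $T_jM_ih-\delta_{ij}E_D(h)$ has negligible $\ell^2$-norm on the ball, simultaneously for all short $h$. Outside the ball $E_D(h)$ is negligible, because $D\subset\cS_t$.

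Consider the terms with $|y|>10R$ and $\mathsf c=1$. Those with $(1|x)_y\geq R$ are obtained by applying to $F_ih$ a matrix with entries from $F_j$, all of whose pieces have $\alpha,\beta\geq R/3$. In the remaining terms $(x|y)_1>9R$, so $(g|y)_1$ and $(1|y)_g$ are both at least $R/3$. After taking adjoints, they are obtained in the same way from a matrix with entries from $F_i$. These matrices are finite, and over all short $h$ they have $\exp(O(N))$ blocks. By \eqref{eq:cut}, both parts have $\ell^2$-norm $\lesssim\exp(-cR/3)$.

Thus $\nor{T_jM_ih-\delta_{ij}E_D(h)}_2\lesssim\exp(-c_2N)$ for all short $h$, where $c_2>0$ does not depend on $\varepsilon$ or $s$. On $\Lambda h\Lambda\cup W_N$ the weight is $\lesssim(1+\wl h)^\nu\exp(3sK_1N)$. Off this set only $E_D(h)$ contributes, with weighted norm $O(\exp(-tN/2))$. There are at most $C\exp(4C\varepsilon N)$ short elements. So, for small $\varepsilon$ and $s$, the operator $T_jM_i-\delta_{ij}E_D$ is negligible on their span.

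If $y$ is supported on long elements, then $M_iy=0$ and
\[\nor{E_D(y)}_*\leq C\nor y_2\leq C\exp(-4sr)\nor y_* .\qedhere\]
\end{proof}

\section{Proofs of Main Theorems}

For each large $N$, fix $X_1,X_2$ satisfying \eqref{eq:trunc} and Proposition \ref{prop:letters}. Let $e$ be a minimal projection of $D$, and put $\varphi=\tau/\tau(e)$. Both theorems will follow from the next statement.

\begin{thm}\label{thm:main}
Let $0<\lambda\leq1/20$. For large $N$, the cumulants of $(X_1e,X_2e)$ in $(eL\G e,\varphi)$ satisfy $|\kappa(w)-\kappa^0(w)|\leq(3\lambda)^{|w|}$ for all words $w$.
\end{thm}

\begin{proof}
\emph{Step 1: reduced products.} For $g,g'\in\Lambda$ and $h$ long, let $\mathsf a(g,h)$ and $\mathsf b(h,g')$ be the indicators of $\sigma_r(h)\preceq g^{-1}$ and $\sigma_r(h^{-1})\preceq g'$. By thinness of triangles and the choice of $D_N$,
\begin{equation}\label{eq:ab}
\mathsf a(g,h)=0\Rightarrow(g^{-1}|h)_1<r,\qquad\mathsf b(h,g')=0\Rightarrow(h^{-1}|g')_1<r .
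\end{equation}
Put
\[\chi(g,h,g')=\begin{cases}1-\mathsf c(g,h,g')&\text{if $h$ is short,}\\(1-\mathsf a(g,h))(1-\mathsf b(h,g'))&\text{if $h$ is long,}\end{cases}\]
with $\mathsf b=\mathsf c=0$ when $g'$ is absent.

For $j_k\in\{1,2\}$ and $z_k\in\cB$, define the \emph{reduced product}
\[S=[j_1,z_1,\dots,j_l,z_l]=\sum_{g_k,h_k}\Big(\prod_{k=1}^lF_{j_k}(g_k)z_k(h_k)\chi(g_k,h_k,g_{k+1})\Big)g_1h_1\cdots g_lh_l .\]
The sum converges in $\cB$ by \eqref{eq:alg}, and $S=1$ if $l=0$. We regard the list of the $j_k$ and $z_k$ as part of the data of $S$, and write $S_m=[j_{m+1},z_{m+1},\dots,j_l,z_l]$.

For $Y\in\cM$, let $Y\tri S$ be the same sum with each term multiplied on the left by $\sum_x\sum_{v\preceq g_1}Y(x,v)x$. Let $Y\tri S=0$ if $l=0$. Finally, for $y\in\cB$ put
\[\langle y|S\rangle=yS-y^\sharp\tri S .\]
This is the product $yS$, with the additional weight $1-\mathsf b(h_0,g_1)$ on the long elements $h_0$ in the support of $y$.

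We claim that
\begin{equation}\label{eq:zero}
\tau(\langle y|S\rangle)=0\qquad\text{if }l\geq1.
\end{equation}
Consider a term $h_0g_1h_1\cdots g_lh_l$ of nonzero weight. Merge each short $h_k$, $k\geq1$, with $g_k$, and omit $h_0$ if it is short. By \eqref{eq:c} and \eqref{eq:ab}, the Gromov products at the junctions are at most $r+\delta$ next to a long $h_k$, and at most $2R+\delta$ elsewhere. Lemma \ref{lem:chain} shows that the product has length at least $c_0N/2>4r$. So the term is not the identity, which proves \eqref{eq:zero}.

\emph{Step 2: absorbing letters.} For $Y\in\cM$ and $z\in\cB$, put
\[Y\odot z=\sum_x\sum_{h\text{ long}}Y(x,\sigma_r(h))z(h)\,xh .\]
Let $Y\odot z^\sharp$ be the marked element with components $Y\odot z^\sharp(\cdot,v)$. Both operations are bounded, by \eqref{eq:alg}. Expanding $\chi(g_1,h_1,g_2)$ as $1-\mathsf c$ or as $1-\mathsf a-\mathsf b+\mathsf{ab}$, we obtain
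\begin{equation}\label{eq:rec}
Y\tri S=P_{j_1}(Y,z_1)\,S_1-Q_{j_1}(Y,z_1)\tri S_1,
\end{equation}
where
\begin{align*}
P_j(Y,z)&=(T_jY)z-(T'_jY)\odot z,\\
Q_j(Y,z)&=(T''_jY)\cdot(z1_{\mathrm{short}})+(T_jY)z^\sharp-(T'_jY)\odot z^\sharp .
\end{align*}
By Proposition \ref{prop:letters}, the bilinear maps $P_j$ and $Q_j$ have negligible norm. Iterating \eqref{eq:rec} gives
\begin{equation}\label{eq:iter}
Y\tri S=\sum_{m=1}^ly_mS_m,\qquad\nor{y_m}_*\leq\theta^m\nor Y_*\prod_{k\leq m}\nor{z_k}_* .
\end{equation}
Here $y_m$ is a multilinear function of $Y,z_1,\dots,z_m$ determined by $j_1,\dots,j_m$. From now on, $\theta$ denotes a negligible quantity, not always the same, which is independent of $l$ and $m$.

\emph{Step 3: multiplying by $X_i$.} Let $\cG=e\cB$, and suppose that $y,z_1,\dots,z_l\in\cG$. Call a sequence $(y_m)_{m\geq0}$ in $\cG$ \emph{small} if $y_m$ is a multilinear function of $y,z_1,\dots,z_m$, determined by $j_1,\dots,j_m$, of norm at most $\theta^{m+1}$. We claim that there are small sequences $(y_m')$ and $(y''_m)$, the second depending also on $i$, such that
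\begin{align}
yS&=e\langle y|S\rangle+\sum_{m=1}^le\langle y'_m|S_m\rangle,\label{eq:R}\\
X_i\,e\langle y|S\rangle&=e[i,y,j_1,z_1,\dots,j_l,z_l]+\delta_{ij_1}\varphi(y)z_1S_1+\sum_{m=0}^ly''_mS_m,\label{eq:Y}\\
|\varphi(yS)|&\leq\theta^l\nor y_*\prod\nor{z_k}_*\qquad(l\geq1).\label{eq:omega}
\end{align}
The middle term in \eqref{eq:Y} is absent if $l=0$.

For \eqref{eq:R}, write $yS=eyS=e\langle y|S\rangle+(ey^\sharp)\tri S$. By \eqref{eq:iter}, the last term is a sum of products $y_mS_m$ with $m\geq1$ and $y_m\in\cG$. Apply the same identity to these, and repeat. Each $S_m$ is reached in at most $2^m$ ways, so the resulting sequence is small.

For \eqref{eq:omega}, use $\varphi(yS)=\varphi(y^\sharp\tri S)$, which holds for every $y\in\cB$ by \eqref{eq:zero}. Iterate in the same way until the reduced product is empty.

For \eqref{eq:Y}, put
\[J_iy=\sum_g\sum_{h\text{ long}}\mathsf a(g,h)F_i(g)y(h)\,gh=\big(T_i((y^*)^\sharp)\big)^* .\]
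The operator $J_i$ has negligible norm, and we let it act on $\cM$ componentwise. The weights in $F_i\langle y|S\rangle$ and in $[i,y,j_1,\dots,z_l]$ differ by $\mathsf c$ on short elements and by $\mathsf a-\mathsf{ab}$ on long ones. Hence
\[F_i\langle y|S\rangle=[i,y,j_1,\dots,z_l]+(J_iy)S-(J_iy^\sharp)\tri S+(M_iy)\tri S .\]
Multiply this on the left by $e$, which commutes with $X_i$. By \eqref{eq:iter}, the terms involving $J_i$ give small sequences, and so does $e(X_i-F_i)\langle y|S\rangle$.

To the last term we apply \eqref{eq:rec}. By Proposition \ref{prop:letters}, $eP_{j_1}(M_iy,z_1)$ differs negligibly from
\[\delta_{ij_1}\,eE_D(y)z_1=\delta_{ij_1}\,eE_D(y)e\,z_1=\delta_{ij_1}\varphi(y)z_1,\]
where we used the minimality of $e$. The bilinear map $(y,z_1)\mapsto Q_{j_1}(M_iy,z_1)$ has norm $O(1)$. By \eqref{eq:iter}, it contributes terms with $m\geq2$ of norm $O(\theta^{m-1})$, and these form a small sequence. This proves \eqref{eq:Y}.

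\emph{Step 4: the Fock model.} Let $\cW=\bigoplus_{l\geq0}\cG\otimes(\C^2\otimes\cG)^{\otimes l}$, with algebraic tensor products, be the space of formal combinations of lists $(y,j_1,z_1,\dots,j_l,z_l)$. Let $\pi$ and $\pi'$ send such a list to $yS$ and to $e\langle y|S\rangle$ respectively. The right-hand sides of \eqref{eq:R} and \eqref{eq:Y} define operators $\mathbf R$ and $\mathbf Y_i$ on $\cW$ with $\pi=\pi'\mathbf R$ and $X_i\pi'=\pi\mathbf Y_i$. Put $\mathbf X_i=\mathbf Y_i\mathbf R$ and $\omega=\varphi\circ\pi$. Then, for every polynomial $P$,
\begin{equation}\label{eq:model}
\varphi(P(X_1,X_2)e)=\omega\big(P(\mathbf X_1,\mathbf X_2)(e)\big).
\end{equation}

Let $\cG^\circ=\cG\cap\ker\varphi$. Let $\cV=\C f_1\oplus\C f_2\oplus\cG^\circ$ with the $\ell^1$-sum norm, and let $\Pi$ be its projection onto $\cG^\circ$. We embed $\cW$ in $\cF$ as follows. Write each entry $z\in\cG$ of a list as $\varphi(z)e+z^\circ$ and expand. Then delete the entries equal to $e$, and replace each $j_k$ by $f_{j_k}$. The list $(e)$ becomes $\Omega$, and no tensor in the image has two adjacent factors from $\cG^\circ$. The first two terms of \eqref{eq:Y} become exactly $L(f_i)$ and $L(f_i^*)$.

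Consider the $m$-th term of a small sequence. Fix $j_1,\dots,j_m$, and fix which of $y,z_1,\dots,z_m$ equal $e$ and which lie in $\cG^\circ$. We obtain a map $T:\cV^{\otimes q}\to\C\oplus\cG^\circ$, where $q\leq2m+1$, which vanishes on tensors of any other pattern and has norm at most $(C\theta)^{m+1}$. If the last of the entries $y,z_1,\dots,z_m$ lies in $\cG^\circ$, this part of the term is implemented on $\cF$ by $L(T)$. If it equals $e$, the next tensor factor must not lie in $\cG^\circ$, and this part is implemented by $L(T)-L(T\otimes\Pi)$. There are $2^{2m+1}$ patterns. Hence
\[\nor{\mathbf R-1}_\lambda\to0,\qquad\nor{\mathbf Y_i-L(f_i)-L(f_i^*)}_\lambda\to0\qquad(N\to\infty),\]
and so $\nor{\mathbf X_i-L(f_i)-L(f_i^*)}_\lambda\to0$.

Extend $\omega$ by zero to tensors with two adjacent factors from $\cG^\circ$. We have $\omega(\Omega)=1$ and $\omega(\cG^\circ)=0$. A list with $l\geq1$ gives tensors of length at most $3l$, so \eqref{eq:omega} shows that $\sum_{q\geq1}\lambda^{-q}\nor{\omega_q}\to0$. The theorem now follows from \eqref{eq:model} and Lemma \ref{lem:fock}.
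\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
An amenable trace restricts to an amenable trace on every unital subalgebra, and $C^*_r\F_2$ has none \cite[Chapter 6]{BO}. So the two cases exclude each other.

Suppose that $A$ has no amenable trace, and take $A_0\subset A$ and $D$ from Lemma \ref{lem:gap}. Let $p$ be a minimal central projection of $A_0''$. Then $p\in A_0\cap D$. Choose a minimal projection $e\leq p$ of $D$. Since $A_0''p$ is a finite factor, $xp\mapsto xe$ is an isomorphism onto $A_0''e$ which preserves the normalized traces. By Theorem \ref{thm:main}, with $3\lambda\leq\lambda_0$, and Proposition \ref{prop:transport}, the algebra $A_0p$ contains a standard free semicircular pair.

Summing over the finitely many $p$ gives a standard free semicircular pair $s_1,s_2$ in $(A_0,\tau)$. Let $f$ be the distribution function of the semicircle law. Then $\exp(2\pi if(s_1))$ and $\exp(2\pi if(s_2))$ are free Haar unitaries in $A$. As $\tau$ is faithful, they generate a copy of $C^*_r\F_2$.
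\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $A=C^*(1,x_1,\dots,x_n)$. By \cite[Theorem 6.2.7]{BO}, an amenable trace $\phi$ on $A$ would satisfy
\[1\leq\sum\phi(x_i^*x_i)\leq\Big\lVert\sum x_i\otimes\bar x_i\Big\rVert<1 .\]
So $A$ has none, and Theorem \ref{thm:A} provides two free Haar unitaries in $A\subset Q$. They generate $L\F_2$.
\end{proof}

\end{document}
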